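\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,parskip,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem*{defi*}{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{conj*}{Conjecture}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Lc}{\mathcal L}
\newcommand{\coWP}{\mathrm{coWP}}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Growth and distortion in co-context-free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
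\maketitle

\begin{abstract}
We prove that a co-context-free group is either virtually abelian or contains a free subsemigroup of rank two. In particular, no group of intermediate growth is co-context-free. We also show that finitely generated abelian subgroups of co-context-free groups are undistorted, and that an element of infinite order has $k$-th roots for only finitely many $k$.
\end{abstract}

\section*{Introduction}

Volume growth is among the first invariants one would like to know for a class of groups. If the Word Problem is context-free, the group is virtually free \cite{MS,Dunwoody}, so its growth is polynomial or exponential. This article deals with the much larger class obtained by asking that the \emph{complement} of the Word Problem be context-free.

\begin{defi*}[Holt--Rees--R\"over--Thomas \cite{HRRT}]
A group $G$ with a finite symmetric generating set $S$ is \emph{co-context-free} if the language
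\[ \coWP(G,S)=\{w\in S^* \mid w\ne 1\text{ in }G\} \]
is context-free. This does not depend on $S$, and passes to finitely generated subgroups.
\end{defi*}

Thompson group $V$ belongs to this class \cite{LS}, and much of the work on the subject has been guided by the following statement.

\begin{conj*}[Lehnert \cite{Lehnert,BMN}]
The co-context-free groups are exactly the finitely generated subgroups of $V$.
\end{conj*}

The action of $V$ on the Cantor set puts strong restrictions on its subgroups. An element of infinite order has roots of bounded degree \cite{Higman}, and cyclic subgroups are undistorted (see \cite{BCR}). Recently, finitely generated subgroups of $V$ were characterised by their actions on context-free graphs \cite{Jaspars,BDPR}. Bodart, D'Angeli, Perego and Rodaro deduced that they are virtually abelian or contain a free subsemigroup \cite[Theorem C]{BDPR}. (Throughout, free subsemigroups have rank two.)

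A co-context-free group comes with no such action, only with a grammar, and the general results in the literature are much weaker. Polycyclic groups and Baumslag--Solitar groups are co-context-free only when they are virtually abelian \cite{HRRT}. Bishop, Bodart, Issini and Perego bound the order of a torsion element of length $n$ by $\exp(O(n^4))$, and the distortion of cyclic subgroups by $\exp(O(n^2))$ \cite[\S2]{BBIP}. One of their aims was to exclude the Grigorchuk group, for which these bounds do not suffice.

We prove that the three restrictions above follow from the grammar alone.

\begin{thm*}
Let $G$ be a co-context-free group.
\begin{itemize}[leftmargin=7mm]
\item Either $G$ is virtually abelian, or it contains a free subsemigroup.\\ \hspace*{\fill}{\normalfont(Theorem \ref{thm:alternative})}
\item Every finitely generated abelian subgroup of $G$ is undistorted.\\ \hspace*{\fill}{\normalfont(Theorem \ref{thm:distortion})}
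\item An element of infinite order has $k$-th roots for only finitely many $k$.\\ \hspace*{\fill}{\normalfont(Theorem \ref{thm:roots})}
\end{itemize}
\end{thm*}

The first item is our main result. It settles the question of growth.

\begin{cor*}
A finitely generated group of subexponential growth is co-context-free if and only if it is virtually abelian. In particular, every co-context-free group has polynomial or exponential growth.
\end{cor*}

This makes no use of torsion or of self-similarity. It applies to the Grigorchuk group \cite{Gri84} as well as to torsion-free groups of intermediate growth \cite{Gri85}. The corollary is false for the larger class of ET0L languages, which contains the co-word problem of the Grigorchuk group \cite{CEF}.

The proof of the alternative has two ingredients.

$\triangleright$ In Section \ref{sec:pumps}, we attach finitely many submonoids of $G$ to a grammar. By pumping in words which explore large balls at several scales, we show that every non-trivial element avoids a conjugate of one of these monoids which is \emph{homogeneous}. In the absence of free subsemigroups, the group of units of a homogeneous monoid has a quasi-transitive Schreier graph.

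$\triangleright$ In Section \ref{sec:alternative}, we show that this graph may be taken finite or two-ended. Derivation trees triangulate paths in it by short chords, in the spirit of Muller and Schupp \cite{MS}. If the graph is one-ended, we produce a word whose derivation tree would contain two crossing intervals.

Section \ref{sec:general} contains the group-theoretic preliminaries. The results on abelian subgroups are proved in Section \ref{sec:abelian}, which only needs the vocabulary of \S\ref{sec:background}.

\section{Groups without free subsemigroups} \label{sec:general}

In the whole article, $G$ is a group with a finite symmetric generating set $S$. The \emph{value} of a word $w\in S^*$ is the element $\bar w\in G$ it represents. For a subgroup $U\le G$, we denote by $U\backslash G$ the Schreier graph, with an edge labelled $s$ from $Ux$ to $Uxs$ for each $s\in S$, and by $d$ its metric.

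The first lemma is folklore, see for instance \cite{LMR} for related statements.

\begin{lemma} \label{lem:ore}
Suppose that $G$ has no free subsemigroup.
\begin{enumerate}[leftmargin=8mm,label={\normalfont(\alph*)}]
\item If $P\subseteq G$ is a submonoid, then $P^{-1}P$ is a subgroup.
\item If $U\le G$ and $pUp^{-1}\subseteq U$, then $pUp^{-1}=U$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $x,y\in P$. Two distinct positive words in $x,y$ have the same value. Cancelling their longest common suffix gives either $px=p'y$ with $p,p'\in P$, or (up to exchanging $x$ and $y$) $px=1$, in which case $(yp)x=y$. Either way $xy^{-1}\in P^{-1}P$. Hence the symmetric set $P^{-1}P$ is closed under products.

(b) Suppose that $x\in U\setminus pUp^{-1}$. Then no positive power of $p$ lies in $U$. A positive word of length $n\ge1$ in the two elements $p$ and $xp$ has its value in $(pUp^{-1})p^n$ or in $x(pUp^{-1})p^n$, according to its first letter. The value therefore determines the length and the first letter, and inductively the whole word. So $p$ and $xp$ generate a free subsemigroup.
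\end{proof}

Next we look for relations of $G$ whose powers cannot be triangulated by short chords in a given Schreier graph.

\begin{defi}
Let $D\ge 1$. A path of positive length in $U\backslash G$ is \emph{$D$-collapsible} if its endpoints are at distance at most $D$, and it is either a single edge or a concatenation of two $D$-collapsible paths.

A non-empty word $z$ is \emph{$D$-essential} at a vertex $o$ if $\bar z=1$, and the $D$-collapsible subpaths of the infinite path labelled $zzz\cdots$ from $o$ have bounded length.
\end{defi}

The next proof plays two large cycles against the absence of free subgroups, an idea which also appears in \cite[\S7]{BDPR}. Finite groups count as virtually cyclic.

\begin{prop} \label{prop:essential}
Suppose that $G$ has no free subsemigroup. Let $U\trianglelefteq Q\le G$, where $Q$ has finite index and $Q/U$ is not virtually cyclic. Then, for every $D\ge1$ and every vertex $o$ of $U\backslash G$, there is a $D$-essential word at $o$.
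\end{prop}
\begin{proof}
The group $Q/U$ acts on $\Gamma=U\backslash G$ by left multiplication. This action is free, preserves labels and has finitely many orbits, so $\Gamma$ is quasi-isometric to $Q/U$. A group with infinitely many ends contains a non-abelian free subgroup, by Stallings' theorem \cite{Stallings}, and such a subgroup would lift to $G$. Hence $\Gamma$ has one end.

The complement of a ball in $\Gamma$ thus has one infinite component and finitely many finite ones. As there are finitely many orbits of vertices, we get integers $s>2D$ and $s'$ with the following property: any two vertices at distance $s$ from a vertex $x$ are joined by a path of length at most $s'$ avoiding the closed ball of radius $2D$ around $x$.

Take a geodesic ray $\rho$ from $o$, and integers $t_1\ge s$ and $t_2>t_1+s+s'+2D$. For $i=1,2$, join $\rho(t_i+s)$ to $\rho(t_i-s)$ by such a detour around $\rho(t_i)$. Both detours stay at distance more than $2D$ from both $\rho(t_1)$ and $\rho(t_2)$. Let $\Lambda$ be the set of vertices lying on the ray or on a detour.

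For $x,y\in\Lambda$ with $d(x,y)\le D$, we define an element of the free group $F(\alpha_1,\alpha_2)$:
\[
\Phi(x,y)=\begin{cases}
\alpha_i & \text{if } x=\rho(k),\ y=\rho(l) \text{ with } k\le t_i<l,\\
\alpha_i^{-1} & \text{if } x=\rho(k),\ y=\rho(l) \text{ with } l\le t_i<k,\\
1 & \text{otherwise.}
\end{cases}
\]
We have $\Phi(x,y)\Phi(y,x')=\Phi(x,x')$ whenever $x,y,x'\in\Lambda$ are pairwise within distance $D$. Indeed, if one of the three terms is $\alpha_i^{\pm1}$, then the three vertices are within $2D$ of $\rho(t_i)$. They therefore lie on the ray, where the identity is clear.

Extend $\Phi$ to paths in $\Lambda$ by multiplying along the edges. By induction, a $D$-collapsible path from $x$ to $y$ is sent to $\Phi(x,y)$, which has length at most $1$.

Let $\gamma_i$ be the closed path which follows the ray from $o$ to $\rho(t_i+s)$, takes the $i$-th detour, and returns to $o$ along the ray. Then $\Phi(\gamma_1)=\alpha_1$ and $\Phi(\gamma_2)=\alpha_1\alpha_2\alpha_1^{-1}$ form a free basis. On the other hand, the labels of $\gamma_1$ and $\gamma_2$ satisfy a non-trivial relation in $G$. This relation is a word $z$ with $\bar z=1$, which labels a closed path at $o$ in $\Lambda$ whose image $W$ under $\Phi$ is non-trivial.

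A subpath of $zzz\cdots$ containing exactly $n\ge1$ full copies of $z$ is sent to $\varphi W^n\varphi'$, with $\abs\varphi,\abs{\varphi'}\le\abs z$. This element has length at least $n-2\abs z$. If the subpath is $D$-collapsible, we conclude that $n\le 2\abs z+1$.
\end{proof}

\section{Pumps and their monoids} \label{sec:pumps}

In this section and the next, we fix a context-free language $\Lc\subseteq S^*$ which contains \emph{no word of value $1$}. The main example is $\coWP(G,S)$ for $G$ co-context-free.

\subsection{Background} \label{sec:background}

We fix a grammar for $\Lc$ in Chomsky normal form, so that all rules are of the form $X\to YZ$ or $X\to s$ (see \cite{HU}). Let $m$ be the number of variables. For a variable $X$, let $[X]\subseteq G$ be the set of values of the words derived from $X$.

A word $w$ has \emph{positions} $0,1,\ldots,\abs w$, and $w_k\in G$ denotes the value of its prefix of length $k$. We identify an occurrence of a factor with the corresponding interval of positions. The \emph{nodes} of a derivation tree of $w$ are its vertices labelled by variables, and we identify each node with the interval it derives. Two nodes never \emph{cross}: they are nested or have disjoint interiors.

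A \emph{pump} consists of an upper node $[i,j]$ and a lower node $[i',j']\subsetneq[i,j]$ with the same label $X$. The part of the tree between them is a derivation $X\to^*uXv$. The factors $u=[i,i']$ and $v=[j',j]$ are the two \emph{sides} of the pump, and $\abs{uv}\ge1$ is its \emph{length}. Deleting or repeating a pump gives a new derivation tree.

\subsection{Closed pumps}

\begin{defi}
A \emph{type} is a pair $\tau=(X,\mathrm{left})$ or $\tau=(X,\mathrm{right})$, where $X$ is a variable. To each of these $2m$ types we attach a submonoid of $G$:
\begin{align*}
M_{(X,\mathrm{left})} &= \{\bar u \mid X\to^* uXv \text{ with } u,v\in S^* \text{ and } \bar v=1\},\\
M_{(X,\mathrm{right})} &= \{\bar v \mid X\to^* uXv \text{ with } u,v\in S^* \text{ and } \bar u=1\}.
\end{align*}
We write $U_\tau=M_\tau\cap M_\tau^{-1}$ for its group of units, and $\Gamma_\tau=U_\tau\backslash G$. Given a variable $Y$, a pair $(x,y)\in G\times G$ is a \emph{$Y$-chord} for $\tau$ if
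\[ x^{-1}y\in[Y] \qquad\text{and}\qquad x[Y]y^{-1}\subseteq M_\tau. \]
\end{defi}

\begin{defi}
A \emph{closed pump} $\lambda$ in a derivation tree of $w\in\Lc$ is a pump whose two sides have value $1$, together with the choice of one side, called its \emph{arc}. The label and the chosen side determine its type $\tau$. Its \emph{base} $a\in G$ is the common value of $w_k$ at the two endpoints of the arc. We set $M(\lambda)=aM_\tau a^{-1}$.
\end{defi}

Consider a node with an endpoint in the interior of the arc. Since nodes do not cross, it is a descendant of the upper node, and it is of one of two \emph{kinds}: either it is contained in the arc, or it strictly contains the lower node. In both cases it belongs to the derivation $X\to^*uXv$ given by $\lambda$.

\begin{lemma} \label{lem:surgery}
Let $\lambda$ be a closed pump of type $\tau$ and base $a$, in a derivation tree of $w\in\Lc$.
\begin{enumerate}[leftmargin=8mm,label={\normalfont(\alph*)}]
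\item We have $\bar w^{-1}\notin M(\lambda)$.
\item If the arc of a closed pump $\lambda'$ lies in the interior of the arc of $\lambda$, then $M(\lambda')\subseteq M(\lambda)$.
\item If a node $[k,l]$ labelled $Y$ is contained in the arc, then $(a^{-1}w_k,a^{-1}w_l)$ is a $Y$-chord for $\tau$.
\item Consider two nodes $[k,l]$ and $[k',l']$ with $k,k'$ in the interior of the arc. If they have the same label and the same kind, and $w_l=w_{l'}$, then
\[ U_\tau a^{-1}w_k=U_\tau a^{-1}w_{k'}. \]
The same holds with the roles of left and right endpoints exchanged.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $x\in M_\tau$. Inserting a derivation which witnesses this at the upper node of $\lambda$ gives a word in $\Lc$ of value $axa^{-1}\bar w$. This value is not $1$.

In the other three parts we modify the derivation $X\to^*uXv$ given by $\lambda$, in such a way that the side opposite to the arc keeps the value $1$. The new value of the arc then belongs to $M_\tau$.

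(b) Let $\sigma$ and $a'$ be the type and base of $\lambda'$, and let $x\in M_\sigma$. Insert a derivation which witnesses this at the upper node of $\lambda'$. This adds a word of value $x$ at a position $k$ inside the arc of $\lambda$ with $w_k=a'$, and a word of value $1$ elsewhere. The new value of the arc is $a^{-1}a'xa'^{-1}a$.

(c) Clearly $w_k^{-1}w_l\in[Y]$. Given $y\in[Y]$, replace the subtree at $[k,l]$ by a derivation of a word of value $y$. The new value of the arc is $a^{-1}w_k\,y\,w_l^{-1}a$.

(d) In the derivation $X\to^*uXv$, replace the part below $[k,l]$ by the part below $[k',l']$. As the two nodes are of the same kind, the result is again a derivation $X\to^*u'Xv'$. It is read by following $w$, except for a jump from $k$ to $k'$ and a jump from $l'$ to $l$. The second jump changes no value, since $w_l=w_{l'}$. The first one takes place in the arc, whose new value is $a^{-1}w_kw_{k'}^{-1}a$. Exchanging the two nodes shows that the inverse of this element is also in $M_\tau$, so it lies in $U_\tau$. The argument for right endpoints is symmetric.
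\end{proof}

Closed pumps exist in words which visit few elements of $G$. The proof is that of Ogden's lemma \cite{Ogden}, keeping track of values.

\begin{lemma} \label{lem:ogden}
Let $K\ge1$ and $N=2^{6(mK^2+1)}$. Suppose that the prefixes of $w\in\Lc$ take at most $K$ values, and that $w$ has a factor $c_1c_2\cdots c_N$ with all $c_t$ non-empty. Then every derivation tree of $w$ has a closed pump whose arc lies in this factor and contains some $c_t$ in its interior.
\end{lemma}
\begin{proof}
Mark the first letter of each $c_t$. Descend from the root, always moving to a child with at least as many marked letters as its sibling. At least $\log_2N$ times, the discarded child contains a marked letter. By symmetry, we may assume that it is the left child at least half of these times. This gives nodes
\[ [i_1,j_1]\supset[i_2,j_2]\supset\cdots\supset[i_n,j_n], \qquad n=3(mK^2+1), \]
such that each $[i_t,i_{t+1}]$ contains a marked letter. For $t\ge2$, the position $i_t$ has marked letters on both sides, so it lies in the factor.

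Among the nodes whose index is a multiple of $3$, two have the same label, the same value $w_{i_t}$ and the same value $w_{j_t}$. They form a closed pump. Its left side contains three consecutive marked letters, hence some $c_t$ in its interior.
\end{proof}

\subsection{Homogeneous types}

\begin{defi}
For a type $\tau$, let $P_\tau=\{p\in G\mid pM_\tau p^{-1}\subseteq M_\tau\}$, and let $Q_\tau$ be the subgroup generated by this monoid. The type $\tau$ is \emph{homogeneous} if $Q_\tau$ has finite index in $G$.
\end{defi}

A \emph{template} is a word over $S\sqcup\{*\}$, and the occurrences of $*$ are its \emph{slots}. Given $A\subseteq G$, an \emph{$A$-filling} of a template is obtained by replacing each slot by a non-empty word of value $1$, all of whose prefixes have values in $A$. Different slots may receive different words, of arbitrary lengths.

\begin{prop} \label{prop:homogeneous}
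Let $g\in G$, and let $A\subseteq G$ be a finite set containing $1$. There is a template, whose $A$-fillings have value $g$, with the following property. If an $A$-filling belongs to $\Lc$, then each of its derivation trees has a closed pump of homogeneous type whose arc contains a filled slot in its interior.
\end{prop}
\begin{proof}
For each $x\in G$, fix a geodesic word $u_x$, and let $B(R)$ be the ball of radius $R$ in $G$. Define
\[ A_0=A, \qquad R_i=2m\abs{A_i}, \qquad A_{i+1}=B(R_i)A_i. \]
Let $N$ be given by Lemma \ref{lem:ogden} for $K=\abs{A_{2m}}+\abs{u_g}$. We define templates by
\[ T_0=*, \qquad T_{i+1}=\prod_{x\in B(R_i)} u_x\,T_i^N\,u_x^{-1}, \]
with the product taken in any order. The prefixes of an $A$-filling of $T_i$ have values in $A_i$. We claim that $T_{2m}^Nu_g$ is as required. Consider a derivation tree of one of its $A$-fillings, and note that the prefixes of this word take at most $K$ values.

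Write $\sigma\preccurlyeq\tau$ if some conjugate of $M_\sigma$ is contained in $M_\tau$. This is a preorder on types. Say that a closed pump has \emph{level $i$} if its arc contains a filled copy of $T_i$ in its interior. By Lemma \ref{lem:ogden}, there is a closed pump of level $2m$.

Let $\lambda$ have level $i+1$, type $\tau$ and base $a$, and let $b\in G$ be the value at the position where its copy of $T_{i+1}$ starts. For each $x\in B(R_i)$, we apply Lemma \ref{lem:ogden} to the factor $T_i^N$ following $u_x$. We get a closed pump $\lambda_x$ of level $i$, with some type $\sigma_x$ and base $a_x\in bxA_i$. By Lemma \ref{lem:surgery}(b),
\begin{equation} \label{eq:nested}
a_xM_{\sigma_x}a_x^{-1}\subseteq aM_\tau a^{-1},
\end{equation}
so $\sigma_x\preccurlyeq\tau$. If some $\sigma_x$ is strictly smaller than $\tau$, we replace $\lambda$ by $\lambda_x$ and start again. This can happen at most $2m-1$ times. We therefore reach a closed pump $\lambda$ of level $i+1\ge1$ for which $\tau\preccurlyeq\sigma_x$ for all $x$.

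For each type $\sigma\succcurlyeq\tau$, fix $f_\sigma\in G$ with $f_\sigma M_\tau f_\sigma^{-1}\subseteq M_\sigma$. Then \eqref{eq:nested} gives $a^{-1}a_xf_{\sigma_x}\in P_\tau$, hence
\[ Q_\tau a^{-1}bx\in\bigl\{Q_\tau f_\sigma^{-1}y^{-1} \;\big|\; \sigma\succcurlyeq\tau,\ y\in A_i\bigr\} \qquad\text{for all }x\in B(R_i). \]
So a ball of radius $R_i$ in the connected graph $Q_\tau\backslash G$ has at most $2m\abs{A_i}=R_i$ vertices. This graph must be finite, that is, $\tau$ is homogeneous.
\end{proof}

\section{The alternative} \label{sec:alternative}

Until the end of the proof of Theorem \ref{thm:separation}, we assume that $G$ has no free subsemigroup. By Lemma \ref{lem:ore}, we have $Q_\tau=P_\tau^{-1}P_\tau$ and $U_\tau\trianglelefteq Q_\tau$ for every type $\tau$. In particular, $Q_\tau$ acts on $\Gamma_\tau$ by label-preserving automorphisms.

\subsection{Chords and tiles}

\begin{lemma} \label{lem:chords}
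There is an integer $c\ge1$ such that $d(U_\tau x,U_\tau y)\le c$ for every homogeneous type $\tau$, every variable $Y$ and every $Y$-chord $(x,y)$ for $\tau$.
\end{lemma}
\begin{proof}
If $(x,y)$ and $(x,y')$ are $Y$-chords, then $y'y^{-1}=x(x^{-1}y')y^{-1}\in M_\tau$. By symmetry, $U_\tau y=U_\tau y'$. Moreover, if $(x,y)$ is a $Y$-chord and $p\in P_\tau$, then $(px,py)$ is a $Y$-chord.

Now let $(x,y)$ and $(x',y')$ be $Y$-chords with $Q_\tau x=Q_\tau x'$. There are $p,p'\in P_\tau$ with $px=p'x'$, and it follows that $U_\tau py=U_\tau p'y'$. Since $p$ and $p'$ act by isometries,
\[ d(U_\tau x,U_\tau y)=d(U_\tau x',U_\tau y'). \]
This distance thus depends only on $\tau$, $Y$ and the coset $Q_\tau x$, for which there are finitely many choices.
\end{proof}

Fix a derivation tree of $w\in\Lc$, and a closed pump of homogeneous type $\tau$ and base $a$. We view $w$ as the path $k\mapsto U_\tau a^{-1}w_k$ in $\Gamma_\tau$, and its factors as subpaths. By Lemmas \ref{lem:surgery}(c) and \ref{lem:chords}, every node contained in the arc is $c$-collapsible.

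Let $I$ be a non-empty factor in the interior of the arc. The \emph{tiles} of $I$ are the maximal nodes contained in $I$, so that $I$ is the concatenation of its tiles. The parent of a tile shares one endpoint with it, which we call the \emph{near end} of the tile. The other endpoint of the parent lies outside $I$, and we call it the \emph{far end}.

\begin{lemma} \label{lem:tiles}
Suppose that the far ends of the tiles of $I$ lie in a union of $J$ disjoint intervals of positions, on each of which $k\mapsto w_k$ takes at most $K$ values. Then $I$ is a concatenation of at most $2J$ paths which are $2mKc$-collapsible.
\end{lemma}
\begin{proof}
The tiles whose far end is to the left of $I$ come before those whose far end is to the right, as otherwise two parents would cross. Within each of these two families, the parents are nested, so the far ends vary monotonically. The tiles therefore split into at most $2J$ runs of consecutive tiles, such that the far ends in a run lie on the same side of $I$ and in the same interval.

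In one run, there are at most $m$ labels and two kinds for the parents, and at most $K$ values at the far ends. By Lemma \ref{lem:surgery}(d), the near ends occupy at most $2mK$ vertices of $\Gamma_\tau$. All endpoints of the tiles in the run, except one, are near ends, and consecutive endpoints are within distance $c$. Hence all these endpoints are pairwise within distance $2mKc$. Adding the tiles one at a time shows that the run is $2mKc$-collapsible.
\end{proof}

\subsection{Virtually abelian quotients}

We prove a more precise form of the alternative, which applies to one element at a time.

\begin{thm} \label{thm:separation}
Let $G$ be a finitely generated group without free subsemigroups, and let $\Lc\subseteq S^*$ be a context-free language containing no word of value $1$. There is a homomorphism $\pi$ from $G$ onto a virtually abelian group such that $\pi(g)\ne1$ whenever $\Lc$ contains all words of value $g$.
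\end{thm}
\begin{proof}
Call a homogeneous type $\tau$ \emph{good} if $Q_\tau/U_\tau$ is virtually cyclic, and \emph{bad} otherwise. Let $H$ be the intersection of all conjugates of the subgroups $U_\tau$ with $\tau$ good, and let $G_0$ be the intersection of all conjugates of the corresponding $Q_\tau$. Both intersections are finite ones, $G_0$ has finite index in $G$, and $G_0/H$ embeds in a finite product of virtually cyclic groups. So $G/H$ is virtually abelian, and we let $\pi$ be the quotient map.

Suppose that $\Lc$ contains all words of value $g$. By Lemma \ref{lem:surgery}(a), it suffices to find a closed pump of good type in a derivation tree of one of these words. If there is no bad type, Proposition \ref{prop:homogeneous} provides it. We now assume that bad types exist.

\textbf{Step 1: two families of relations.} For each bad type $\tau$, choose one vertex $o$ in each $Q_\tau$-orbit of $\Gamma_\tau$. This gives a finite list of pairs $(\tau,o)$. Using Proposition \ref{prop:essential}, we choose for each pair
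\begin{itemize}[leftmargin=7mm]
\item a word $z_{\tau,o}$ which is $2mc$-essential at $o$, and then
\item a word $r_{\tau,o}$ which is $2mKc$-essential at $o$, where $K$ is the maximal length of the words $z_{\tau',o'}$ over the whole list.
\end{itemize}
Let $\kappa$ be a common bound for the lengths of collapsible subpaths in these finitely many conditions. Let $A$ be the set of values of the prefixes of all these words.

\textbf{Step 2: the word $w$.} Take the template given by Proposition \ref{prop:homogeneous} for $g$ and $A$. We fill each slot with a word of the form
\[ \prod_{(\tau,o)} z_{\tau,o}^{\,n}\; r_{\tau,o}^{\,n'}, \]
where the positive exponents $n,n'$ are chosen separately for each factor of each slot. Whatever the exponents, the result $w$ is an $A$-filling, so it has value $g$ and belongs to $\Lc$. We number these factors $Z_1R_1,\ldots,Z_tR_t$ from left to right in $w$, where $Z_i$ is the power of $z_{\tau,o}$ and $R_i$ the power of $r_{\tau,o}$.

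Let $\mu_i$ be the number of letters to the right of $R_i$ which belong to no $Z_j$, and let $p_i$ be the number of letters to the left of $Z_i$. We first choose the exponents of $R_t,R_{t-1},\ldots,R_1$, in this order, and then those of $Z_1,Z_2,\ldots,Z_t$, so that
\begin{equation} \label{eq:exponents}
\abs{R_i}>2\kappa\,(t+\mu_i) \qquad\text{and}\qquad \abs{Z_i}>2\kappa\,(p_i+\abs{R_i}).
\end{equation}
In each inequality, the right-hand side depends only on earlier choices.

\textbf{Step 3: a crossing.} Take a derivation tree of $w$. By Proposition \ref{prop:homogeneous}, it has a closed pump of homogeneous type $\tau$ whose arc contains a filled slot in its interior. Suppose that $\tau$ is bad.

All the factors $Z_i$ and $R_i$ in this slot start at the same vertex of $\Gamma_\tau$, which lies in the orbit of one of the chosen vertices $o$. Let $Z_i=[p,e]$ and $R_i=[e,q]$ be the factors of this slot associated with $(\tau,o)$, so that $p=p_i$.

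Suppose that no tile of $Z_i$ has its far end to the right of $q$. Then the far ends lie among $p_i+\abs{R_i}$ positions. We apply Lemma \ref{lem:tiles} with intervals reduced to single positions, and see that $Z_i$ is a concatenation of at most $2(p_i+\abs{R_i})$ paths which are $2mc$-collapsible. Each has length at most $\kappa$, contradicting \eqref{eq:exponents}. So there is a node
\[ [k,l] \qquad\text{with}\qquad p\le k<e \quad\text{and}\quad l>q. \]

Suppose that no tile of $R_i$ has its far end to the left of $p$. Then each far end lies in one of $Z_i,\ldots,Z_t$, or is one of at most $\mu_i$ further positions. On each $Z_j$, the prefixes of $w$ take at most $K$ values. By Lemma \ref{lem:tiles}, $R_i$ is a concatenation of at most $2(t+\mu_i)$ paths which are $2mKc$-collapsible, again contradicting \eqref{eq:exponents}. So there is a node
\[ [k',l'] \qquad\text{with}\qquad k'<p \quad\text{and}\quad e<l'\le q. \]

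We have $k'<k<l'<l$, so these two nodes cross. This is impossible, hence $\tau$ is good.
\end{proof}

\begin{thm} \label{thm:alternative}
A co-context-free group is either virtually abelian or contains a free subsemigroup.
\end{thm}
\begin{proof}
If $G$ has no free subsemigroup, apply Theorem \ref{thm:separation} to $\Lc=\coWP(G,S)$. The resulting homomorphism is injective.
\end{proof}

A group containing a free subsemigroup has exponential growth, and finitely generated virtually abelian groups are co-context-free \cite{HRRT}. This proves the corollary stated in the introduction. As finitely generated virtually abelian groups also embed in $V$, we see that Lehnert's conjecture holds for all groups without free subsemigroups.

\begin{rem}
Finitely generated virtually abelian groups are residually finite. So in a group without free subsemigroups, Theorem \ref{thm:separation} shows that if a context-free language separates the words of value $g$ from those of value $1$, then a regular language already does.
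\end{rem}

\section{Abelian subgroups} \label{sec:abelian}

In this section $G$ is co-context-free and $\Lc=\coWP(G,S)$, with a grammar as in \S\ref{sec:background}. Pumping inside an abelian subgroup only adds a constant to the value of a word. This is the principle behind the use of Parikh's theorem in \cite{HRRT} and \cite[\S2.3]{BBIP}. We combine it with a pumping lemma in which some letters are excluded, a variant of \cite{BM}.

\begin{lemma} \label{lem:frozen}
Let $\ell=m2^{m+1}$. Consider a derivation tree, rooted at any variable, of a word in which $e$ letters are declared \emph{frozen}. If the word has length more than $\ell(e+1)$, then there is a pump of length at most $\ell$ whose sides contain no frozen letter.
\end{lemma}
\begin{proof}
Suppose that some node without frozen letters has length more than $2^m$. A minimal such node has length at most $2^{m+1}$, and it contains a pump. So we may assume that $e\ge1$ and that all nodes without frozen letters have length at most $2^m$.

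The nodes with exactly one child node containing frozen letters form at most $2e-1$ descending chains. If one chain has $m$ nodes, then a label is repeated among these nodes and the next one below, and we get a suitable pump of length at most $m2^m$. Otherwise the word has length at most $e+(2e-1)(m-1)2^m\le\ell e$.
\end{proof}

\subsection{Distortion}

\begin{thm} \label{thm:distortion}
Finitely generated abelian subgroups of co-context-free groups are undistorted.
\end{thm}
\begin{proof}
It suffices to treat a subgroup $A\simeq\Z^n$, which we write additively. We may assume that $S$ contains the set $S_A$ formed by a basis of $A$ and its inverses.

Let $\Pi=\{x\in\Z^n \mid \norm x_1\le\ell\}$. For each subset $\Pi'\subseteq\Pi$, the cone $\R_{\ge0}\Pi'$ is defined by finitely many inequalities $\psi\ge0$, where $\psi$ is a linear form with integer coefficients. Let $\Psi$ be the finite set of all forms obtained in this way. By Carath\'eodory's theorem and Cramer's rule, there is an integer $M\ge1$ such that $My\in\N\Pi'$ whenever $\Pi'\subseteq\Pi$ and $y\in\Z^n\cap\R_{\ge0}\Pi'$. Here $\N\Pi'$ is the monoid generated by $\Pi'$.

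\textbf{Claim.} There is a constant $C$ such that, for all $x\in A$ and $y\in A\setminus\{0\}$, some $\psi\in\Psi$ satisfies
\[ \psi(y)>0 \qquad\text{and}\qquad \psi(x)\le M\psi(y)+C(\norm x_S+1). \]

$\triangleright$ Let $h\in S^*$ be a geodesic word for $x$, and let $b\in S_A^*$ have value $My-x$. Then $hb\in\Lc$. Take a derivation tree, freeze the letters of $h$, and delete pumps using Lemma \ref{lem:frozen} until we reach a word $hb'$ of length at most $\ell(\abs h+1)$. Each deleted pump consists of letters to the right of $h$, whose sum lies in $\Pi$. Let $\Pi'$ be the set of these sums.

Restoring the pumps in reverse order, with arbitrary positive multiplicities, we obtain words in $\Lc$ with any prescribed value in $My+\N\Pi'$. This set therefore does not contain $0$, so $-y\notin\R_{\ge0}\Pi'$. Choose $\psi\in\Psi$ which is non-negative on $\Pi'$ and satisfies $\psi(y)>0$. Then
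\[ M\psi(y)-\psi(x)=\psi(\bar b)\ge\psi(\bar b')\ge-C(\abs h+1), \]
where $C$ depends only on $\ell$ and $\Psi$. \hfill$\triangleleft$

Suppose that $A$ is distorted. There are $x_j\in A$ with $\norm{x_j}_1/(\norm{x_j}_S+1)\to\infty$, and we may assume that $x_j/\norm{x_j}_1$ converges to some $\xi\ne0$. The cone
\[ \bigl\{y\in\R^n \;\big|\; \psi(y)\le0\text{ for all }\psi\in\Psi\text{ such that }\psi(\xi)\le0\bigr\} \]
is rational and contains $\xi$, so it contains an integer vector $y\ne0$. Apply the claim to $x_j$ and $y$. Passing to a subsequence, the same form $\psi$ works for all $j$. Dividing by $\norm{x_j}_1$ and taking the limit gives $\psi(\xi)\le0$. Since $\psi(y)>0$, this contradicts the choice of $y$.
\end{proof}

For cyclic subgroups, this replaces the bound $\exp(O(n^2))$ of \cite[\S2.3]{BBIP} by a linear one.

\subsection{Roots}

\begin{thm} \label{thm:roots}
Let $g$ be an element of infinite order in a co-context-free group. Then $g$ has a $k$-th root for only finitely many $k\ge1$.
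\end{thm}
\begin{proof}
We may assume that $g\in S$. Suppose that $r\in S^*$ satisfies $\bar r^k=g$ with $k>m$. We identify $\langle\bar r\rangle$ with $\Z$, so that $r$ has value $1$, the letter $g$ has value $k$, and no word of $\Lc$ has value $0$. Set
\[ N=\ell(2\abs r+1)+1, \qquad E=2k(m+1)(N+2), \qquad M=E!. \]
Let $n\ge M$ be a large multiple of $k(m+1)$, and consider
\[ w=(g^Nr)^n\,(g^{-1})^t, \qquad t=nN+\tfrac nk+M\le n(N+2). \]
This word has value $-kM$, so it has a derivation tree.

First, every node contained in $(g^Nr)^n$ has length less than $N$. Otherwise, a minimal node of length at least $N$ has length less than $2N$, so it meets at most two copies of $r$. Freezing their letters, Lemma \ref{lem:frozen} gives a pump made of $j$ letters from the factors $g^N$, with $1\le j\le\ell\le E$. Repeating it $M/j$ more times gives a word of value $0$, which is impossible.

Now consider the chain of nodes containing the last letter of $(g^Nr)^n$. Their right endpoints lie in $(g^{-1})^t$. By the previous paragraph, their left endpoints advance by less than $N$ at each step. So for each $i\le n$ we can choose a node $\nu_i$ in this chain whose left endpoint lies in the $i$-th factor $g^N$.

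Split $\nu_1,\ldots,\nu_n$ into groups of $m+1$ consecutive nodes. In each group two nodes have the same label, which gives $n/(m+1)$ disjoint pumps. The sides of each pump consist of letters $g^{\pm1}$ and of between $1$ and $m$ full copies of $r$. The sum of their values is thus not divisible by $k$, and in particular it is non-zero.

The right sides have total length at most $t$, so at least half of them have length at most $2(m+1)(N+2)$. For these pumps, the sum has absolute value at most $E$. If $n$ is large enough, $kM$ of them have the same sum $\delta$, and $\delta$ divides $M$. If $\delta>0$, we repeat one of them $kM/\delta$ more times. If $\delta<0$, we delete $kM/\abs\delta$ of them. In both cases we get a word of value $0$ in $\Lc$, a contradiction.
\end{proof}

\begin{cor}
No co-context-free group contains a non-cyclic subgroup of $\Q$. In particular, the finitely presented groups $\overline T$ and $V\!\mathcal A$, which contain $\Q$ by \cite{BHM}, are not co-context-free.
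\end{cor}

\section{Further questions}

The free subsemigroup in Theorem \ref{thm:alternative} is found through a grammar, which changes with the generating set. We have no uniform control on the length of its generators.

\textbf{Question.} Does every co-context-free group of exponential growth have uniform exponential growth?
\[ *** \]
The corollary in the introduction holds for context-free languages and fails for ET0L languages. Our proof ends with the fact that nodes do not cross, which has no direct analogue for multiple context-free grammars.

\textbf{Question.} Is there a group of intermediate growth whose co-word problem is multiple context-free?
\[ *** \]
It is conjectured in \cite{BBIP} that a torsion element of length $n$ in a co-context-free group has order at most $\exp(O(n^2))$. The same article asks whether this period growth can be unbounded and at most polynomial. We settle neither problem. Theorem \ref{thm:alternative} only shows that a co-context-free group with unbounded period growth contains a free subsemigroup. For such groups the proof of Lemma \ref{lem:chords} is no longer available, and one would need another way to control long chords.

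\end{document}
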